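\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Removable Limit Sets and Gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which geometrically finite Kleinian groups have conformally removable limit sets, and which critically fixed anti-rational maps have conformally removable Julia sets. The only obstruction is topological. Call a compact set a gasket if its complementary components are Jordan domains, at least two in number, whose diameters tend to zero and whose boundaries meet pairwise in finite sets. We prove that no gasket is conformally removable; in particular, the Apollonian gasket is not. Conversely, a limit set or Julia set as above which contains no gasket is removable. For kissing reflection groups and critically fixed anti-rational maps, the answer is read off from the associated planar graph by a finite procedure.
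\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

A compact set $K\subset\hC$ is \emph{conformally removable} if every homeomorphism of $\hC$ that is conformal off $K$ is a M\"obius map. In dynamics, this property turns a conjugacy assembled on the complement of a limit set into a rigidity theorem.

Lazebnik, Makarov and Mukherjee \cite{LMM21} showed that Suffridge polynomials and Crofoot--Sarason anti-polynomials are classified by the same bi-angled trees. They observed that in the lowest degree, the uniqueness of a Suffridge polynomial with a given tree follows from the removability of the limit set of its Schwarz reflection. In higher degrees no such removability theorem was known, and they used a pullback argument.

Their correspondence has since become part of a larger one \cite{LMM22,LLM22,Gey}. Every simple $2$-connected plane graph $\cG$ is the contact graph of a circle packing, and the reflections in the circles generate a \emph{kissing reflection group} $\Gamma_\cG$. The same graph determines an anti-rational map $R_\cG$ all of whose critical points are fixed. A homeomorphism of the sphere carries the Julia set of $R_\cG$ to the limit set of $\Gamma_\cG$ \cite{LMMN}. Crofoot--Sarason anti-polynomials arise when $\cG$ is a triangulated polygon, the bi-angled tree being dual to the triangulation. The tetrahedron gives the Apollonian gasket \cite{LLMM}.

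Which of these sets are removable? Boundaries of John and H\"older domains are, by theorems of Jones \cite{Jon} and Jones--Smirnov \cite{JS}. Lyubich, Merenkov, Mukherjee and Ntalampekos \cite{LMMN} combined this with David surgery to prove that the limit set of $\Gamma_\cG$ is removable when $\cG$ is outerplanar, and to obtain a proof of the uniqueness of Suffridge polynomials by removability. Luo, Mj and Mukherjee \cite{LMjM} treated geometrically finite groups on Bers boundaries. In all these cases the set in question is the boundary of a single complementary component.

In the other direction, Ntalampekos proved that the standard Sierpi\'nski gasket \cite{Nta19} and all Sierpi\'nski carpets \cite{Nta21} are non-removable. His proof for the gasket uses its Euclidean geometry, and he asked about its homeomorphic copies. The Apollonian gasket is removable for continuous $W^{1,p}$ functions when $p>2$ \cite{Nta20}, and its conformal removability is recorded as an open question in \cite[\S1]{LMMN}. In the present work we settle the question for every $\cG$, and for every geometrically finite Kleinian group.

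\subsection{Overview and Statement of Main Results}

\begin{definition}
A \emph{packing} is a family of at least two pairwise disjoint Jordan domains in $\hC$, called \emph{discs}, such that
\begin{enumerate}
\item for each $\varepsilon>0$, only finitely many discs have spherical diameter greater than $\varepsilon$, and
\item the boundaries of any two discs have finitely many points in common.
\end{enumerate}
The complement of the union of the discs of a packing is called a \emph{gasket}.
\end{definition}

This notion is invariant under homeomorphisms of the sphere. The discs are not required to touch, so carpets are included.

\begin{thmx}\label{thmA}
No gasket is conformally removable.
\end{thmx}

\begin{cor*}
The Apollonian gasket is not conformally removable. The same holds for the complement of any union of two or more disjoint open round discs other than a round circle, and for the image of the Sierpi\'nski gasket under any homeomorphism of the sphere.
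\end{cor*}

Our second result says that for Kleinian groups there is no other obstruction. Kleinian groups may have torsion and orientation-reversing elements. We write $\Lambda(\Gamma)$ for the limit set and $\Omega(\Gamma)$ for its complement.

\begin{definition}\label{linked_def}
A $\Gamma$-invariant partition of the set of components of $\Omega(\Gamma)$ is \emph{sparse} if every subgroup of $\Gamma$ that preserves each of two distinct classes is elementary. The group $\Gamma$ is \emph{linked} if it has no sparse partition with more than one class.
\end{definition}

Informally, one merges two components when they have a non-elementary common stabilizer, merges the resulting classes by the same rule, and so on. The group is linked if everything merges.

\begin{thmx}\label{thmB}
Let $\Gamma$ be a geometrically finite Kleinian group with $\Omega(\Gamma)\neq\emptyset$. The following are equivalent:
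\begin{enumerate}
\item $\Lambda(\Gamma)$ is conformally removable;
\item $\Lambda(\Gamma)$ contains no gasket;
\item $\Gamma$ is linked;
\item every continuous function $u:\hC\to\R$ that lies in $W^{1,2}(\Omega(\Gamma))$ lies in $W^{1,2}(\hC)$.
\end{enumerate}
\end{thmx}

In particular, removability of such a limit set depends only on its topological position in the sphere. The equivalence of (1) and (4) answers, for these sets, a question raised by Jones \cite{Jon}.

For the groups $\Gamma_\cG$ the condition becomes finite. Let $\cG$ be a simple $2$-connected plane graph with at least three vertices. The \emph{vertices} of a set of faces are the vertices lying on at least one of them. We call $\cG$ \emph{linked} if, in every partition of its faces into at least two classes, some two classes have at least three vertices in common. To test this, start from the individual faces and keep merging classes with three common vertices. The graph is linked exactly when a single class remains.

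\begin{thmx}\label{thmC}
The following are equivalent:
\begin{enumerate}
\item the graph $\cG$ is linked;
\item the limit set of $\Gamma_\cG$ is conformally removable;
\item the Julia set of $R_\cG$ is conformally removable.
\end{enumerate}
\end{thmx}

Every critically fixed anti-rational map of degree at least two is conjugate to some $R_\cG$. Table~\ref{table} gives examples. We do not treat degenerate Kleinian groups or general hyperbolic rational maps, except where Theorem~\ref{thmA} applies directly.

\begin{table}[ht]
\begin{tabular}{|l|l|c|}
\hline
Graph $\cG$ & Comment & Removable\\
\hline
triangulated polygon & Crofoot--Sarason anti-polynomials & yes\\
$K_{2,n}$, $n\geq3$ & no face contains all vertices & yes\\
$K_4$ & Apollonian gasket & no\\
$K_4$ with one edge subdivided & no face contains all vertices & yes\\
any $3$-connected graph & faces share at most two vertices & no\\
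\hline
\end{tabular}
\medskip
\caption{Examples for Theorem~\ref{thmC}. The first row is known from \cite{Jon,LMMN}.}
\label{table}
\end{table}

\subsection{Discussion of Proof Methods}

Theorem~\ref{thmA} is proved in Section~\ref{gasket_sec}. We make a homeomorphism conformal on one disc at a time, by shrinking the image of that disc to a star with prescribed tips. This stretches the small discs nearby, and the difficulty is to make the process converge. We arrange that a stretched disc is only half as long, measured from its center, as the disc that stretched it (Proposition~\ref{halving}). Inductive constructions of exceptional homeomorphisms appear in Bishop's work on flexible curves \cite{Bis} and in \cite{Nta21}, and complementary triangles are collapsed to tripods in \cite{Nta19}. The rapidly thinning collars of Lemma~\ref{coning} are a device from decomposition theory \cite{Dav}.

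In Section~\ref{unlinked_sec} we find a gasket in the limit set of a group which is not linked. A sparse partition colours the components of $\Omega(\Gamma)$. We cut the Kleinian manifold along discs and annuli while keeping the colouring non-constant, and the Euler characteristic forces this process to stop.

Section~\ref{linked_sec} proves removability for linked groups. A function $u$ of finite energy gives, for each component of $\Omega(\Gamma)$, a function on $\Gamma$. Components whose functions differ by an element of $\ell^2(\Gamma)$ form the classes of a sparse partition. This step adapts an argument about non-amenable intersections that is familiar in $\ell^2$-cohomology (compare \cite[\S5]{PT}). If there is only one class, then $u$ has finite energy on the Cayley graph, and we finish by integrating over lines as in \cite{JS}. Large intersections between complementary components were also used to prove removability, by different means, for non-simple SLE curves \cite{KMS}. Section~\ref{graph_sec} proves Theorem~\ref{thmC}.

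\section{Preliminaries}

Subsection~\ref{hull_subsec} concerns plane topology, and Subsection~\ref{kleinian_subsec} lists the facts on Kleinian groups that we quote. Subsection~\ref{sobolev_subsec} contains two lemmas used in both of our proofs of removability.

\vspace{2mm}
\textbf{Notation.} The unit disc and circle are denoted by $\D$ and $\T$. Diameters of bounded sets are Euclidean.

\subsection{Hulls}\label{hull_subsec}

Every complementary component of a non-degenerate locally connected continuum without cut points is a Jordan domain \cite[Chapter~VI, \S2]{Why}. The closure of a domain has no cut points.

Let $V$ be a bounded domain with locally connected closure, and let $G$ be the component of $\hC\setminus\overline V$ containing $\infty$. The \emph{hull} of $V$ is the Jordan domain $\widehat V:=\hC\setminus\overline G$. It satisfies
\[
V\subset\widehat V,\qquad \partial\widehat V\subset\partial V,\qquad \diam\widehat V=\diam V.
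\]
Let $V_1,V_2$ be two disjoint domains of this kind. Then $V_1$ is either contained in $\widehat V_2$, in which case $\widehat V_1\subset\widehat V_2$, or disjoint from it. If neither domain lies in the hull of the other, then the connected set $\widehat V_1$ misses $\partial\widehat V_2$ and is not contained in $\widehat V_2$, so the hulls are disjoint.

\subsection{Kleinian Groups}\label{kleinian_subsec}

Let $\Gamma$ be geometrically finite with $\Omega(\Gamma)\neq\emptyset$. Then $\Lambda(\Gamma)$ has zero area \cite{Ahl}, and every finitely generated subgroup of $\Gamma$ is geometrically finite, by a theorem of Thurston \cite[Proposition~7.1]{Mor}. Let $L$ be such a subgroup which is torsion-free and orientation-preserving, and put
\[
M_L:=(\mathbb H^3\cup\Omega(L))/L.
\]
This manifold is the union of a compact set and finitely many standard cusp neighborhoods \cite{Bow}. Its Euler characteristic $\chi(L)$ is an integer, and $\chi(L)\leq0$ if $L$ is non-trivial. We use the following facts.

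\begin{enumerate}
\item[(K1)] The spherical diameters of the components of $\Omega(L)$ tend to zero. If $U\neq V$ are components, then $\partial U\cap\partial V$ is the limit set of their common stabilizer \cite{Mas}.
\item[(K2)] A simply connected component of $\Omega(L)$ has locally connected boundary \cite{AM}.
\item[(K3)] Suppose that $L$ is non-elementary and $\partial M_L$ is incompressible. There is a compact \emph{characteristic submanifold} of $M_L$, with $\pi_1$-injective components, into which every essential singular annulus in $(M_L,\partial M_L)$ with loxodromic core can be homotoped. Each component either has abelian fundamental group, or is an interval bundle over a surface of negative Euler characteristic which meets $\partial M_L$ exactly in its horizontal boundary. This is the theory of Jaco--Shalen and Johannson for pared manifolds; see \cite[Chapters~2 and~5]{CM}.
\end{enumerate}

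\subsection{Sobolev Functions}\label{sobolev_subsec}

Call a compact set $X$ of zero area \emph{Sobolev removable} if every continuous $u:\hC\to\R$ in $W^{1,2}(\hC\setminus X)$ belongs to $W^{1,2}(\hC)$. Such a set is conformally removable. Indeed, a homeomorphism of the sphere that is conformal off $X$ has finite spherical energy there. It is therefore in $W^{1,2}(\hC)$, and is conformal by Weyl's lemma.

\begin{lem}\label{lines}
Let $X\subset\C$ be compact of zero area, and let $u\in W^{1,2}(\hC\setminus X)$ be continuous on $\hC$. Suppose that for almost every horizontal or vertical line $\ell$ there are closed intervals $I_1,I_2,\ldots\subset\R$ with $\sum|I_k|<\infty$ and the following property. For each $x\in\ell\cap X$ there are sequences $t_n\to u(x)$ and $k_n\to\infty$ with $t_n,t_{n+1}\in I_{k_n}$. Then $u\in W^{1,2}(\hC)$.
\end{lem}

\begin{proof}
Fix such a line and let $E_m:=\bigcup_{k\geq m}I_k$. A tail of each sequence $(t_n)$ lies in one component of $E_m$. Since $E_m$ has countably many components, $u(\ell\cap X)\setminus E_m$ is countable. Letting $m\to\infty$, we see that $u(\ell\cap X)$ has measure zero.

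For almost every $\ell$, the function $u$ is locally absolutely continuous on $\ell\setminus X$, and $|\nabla u|$ is integrable on bounded parts of $\ell\setminus X$. For a segment $[a,b]\subset\ell$ we then have
\[
|u(b)-u(a)|\leq|u([a,b])|=|u([a,b]\setminus X)|\leq\int_{[a,b]\setminus X}|\nabla u|.
\]
So $u$ is absolutely continuous on almost every line, with square integrable derivatives.
\end{proof}

For a function $f$ on a group $\Gamma$ and $h\in\Gamma$, write $f^h(g):=f(gh)$. The elements $h$ with $f^h-f\in\ell^2(\Gamma)$ form a subgroup.

\begin{lem}\label{free}
Let $f:\Gamma\to\R$ tend to zero at infinity. If $f^h-f\in\ell^2(\Gamma)$ for all $h$ in a non-abelian free subgroup, then $f\in\ell^2(\Gamma)$.
\end{lem}

\begin{proof}
Let $a,b$ be free generators of a rank two subgroup of the given one. The edges $\{g,ga\}$ and $\{g,gb\}$ make $\Gamma$ a disjoint union of $4$-regular trees, whose adjacency operator has norm $2\sqrt3$. Hence
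\[
(4-2\sqrt3)\|\varphi\|_2^2\leq\|\varphi^a-\varphi\|_2^2+\|\varphi^b-\varphi\|_2^2
\]
for finitely supported $\varphi$. For $\varphi=\max(|f|-\varepsilon,0)$ the right side is at most $\|f^a-f\|_2^2+\|f^b-f\|_2^2$. Let $\varepsilon\to0$.
\end{proof}

\section{Gaskets Are Not Removable}\label{gasket_sec}

This section proves Theorem~\ref{thmA}. Fix a packing with gasket $K$, normalized so that one disc $D_0$ contains $\infty$. All homeomorphisms of $\C$ below preserve orientation. A disc \emph{touches} a set if its closure meets that set.

For each bounded disc $D$, fix a homeomorphism $\theta_D:\overline\D\to\overline D$. The paths $t\mapsto\theta_D(t\zeta)$, $0\leq t\leq1$, with $\zeta\in\T$, are the \emph{rays} of $D$.

\begin{definition}
Let $h$ be a homeomorphism of $\C$ and $\eta>0$. We denote by $N_\eta(h,D)$ the least $n$ such that every ray of $D$ can be cut into $n$ subarcs whose images under $h$ have diameter less than $\eta$.
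\end{definition}

By uniform continuity this number is finite, and it equals $1$ for all but finitely many discs. The main step is the following statement.

\begin{prop}\label{halving}
Let $h$ be a homeomorphism of $\C$ and $D$ a bounded disc with $N_\eta(h,D)\leq n$. Let $\cF$ be a finite family of other discs and $O$ an open neighborhood of $\overline D$. There is a homeomorphism $\Theta$ of $\C$, equal to the identity outside $O$ and on the discs of $\cF$, such that:
\begin{enumerate}
\item $\Theta(D)\subsetneq D$, and $h\circ\Theta$ is conformal on $D$;
\item for each disc $D'\neq D$, either $\Theta$ is the identity on $\overline{D'}$, or $\overline{D'}\subset O$ and $N_\eta(h\circ\Theta,D')\leq\lceil n/2\rceil$.
\end{enumerate}
\end{prop}

We refer to the passage from $h$ to $h\circ\Theta$ as \emph{correcting} the disc $D$.

\subsection{Cells, Stars and Cones}

We first surround $D$ by small domains whose boundaries cross no disc.

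\begin{lem}\label{cells}
Let $D$ be a bounded disc and $0<\delta<\diam D$. There are a finite set $P\subset\partial D$ of at least three points and, for each component $\alpha$ of $\partial D\setminus P$, a Jordan domain $C_\alpha$ of diameter less than $\delta$, such that:
\begin{enumerate}
\item the domains $C_\alpha$ are disjoint from each other and from $D$;
\item $\partial C_\alpha\subset K$;
\item $\alpha\subset\partial C_\alpha\cap\partial D\subset\alpha\cup P$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof, ``disc'' means a disc other than $D$. Call a disc \emph{large} if its diameter is at least $\delta/4$, and call a point of $\partial D$ a \emph{contact} if a disc touches it. Each disc has finitely many contacts.

The points of $\partial D$ which are contacts, or have a neighborhood free of contacts, are dense in $\partial D$. Choose a finite set $P_0$ of at least three such points which contains all contacts of large discs and cuts $\partial D$ into arcs of diameter less than $\delta/4$.

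We claim that only finitely many discs touch two different components of $\partial D\setminus P_0$. Otherwise a sequence of them shrinks to a point $p\in P_0$, each touching $\partial D$ on both sides of $p$. By the choice of $P_0$, some disc $D^*$ touches $p$. Join the two contacts of a disc in the sequence by an arc through that disc. This arc cuts off from $\hC\setminus\overline D$ a small domain which contains all points of $\hC\setminus\overline D$ near $p$, and hence contains $D^*$. The diameters of these domains tend to zero, which is a contradiction.

Let $P$ be obtained from $P_0$ by adding all contacts of these finitely many discs. Then no disc touches two components of $\partial D\setminus P$. Indeed, suppose that a disc touches two of them, at $x$ and $y$. It is not one of the discs just used, so $x$ and $y$ lie in one component of $\partial D\setminus P_0$. Between them lies a contact of a second disc, which also touches another component of $\partial D\setminus P_0$. Arcs through the two discs are then disjoint crosscuts of $\hC\setminus\overline D$ with interlaced endpoints, which is impossible.

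Assign each disc which is not large to a component $\alpha$ of $\partial D\setminus P$: the one it touches if there is one, and otherwise a nearest one. The closure of the union of all discs not assigned to $\alpha$ misses $\alpha$. For none of them touches $\alpha$, and in a sequence of discs shrinking to a point of $\alpha$, all but finitely many are assigned to $\alpha$.

We may therefore choose pairwise disjoint Jordan domains $A_\alpha\subset\C\setminus\overline D$ of diameter less than $\delta/2$, with $\overline{A_\alpha}\cap\overline D=\overline\alpha$, such that $A_\alpha$ meets only discs assigned to $\alpha$. Let $V_\alpha$ be the union of $A_\alpha$ and the discs that meet it. These are pairwise disjoint domains of diameter less than $\delta$. Each disc is contained in $V_\alpha$ or disjoint from it, and $D\cap V_\alpha=\emptyset$, so $\partial V_\alpha\subset K$.

The set $\overline{V_\alpha}$ is the union of $\overline{A_\alpha}$ and closed discs which meet it and whose diameters tend to zero. So it is a finite union of arbitrarily small continua, and is locally connected. Moreover, $\overline{V_\alpha}\cap\partial D\subset\alpha\cup P$. Put $C_\alpha:=\widehat{V_\alpha}$. This domain is too small to contain $D$, so it misses $D$, and (2) and (3) follow. By (3), it does not contain $V_\beta$ for $\beta\neq\alpha$. Hence the hulls are disjoint.
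\end{proof}

Next we find the new image of $D$. Write $\theta=\theta_D$, and let $\alpha_1,\ldots,\alpha_k$ be the components of $\partial D\setminus P$. Parametrize the closed arc $\theta^{-1}(\overline{\alpha_j})\subset\T$ by $\zeta_j(a)$, $-1\leq a\leq1$. For $s\in[\frac12,1)^k$, define the \emph{star}
\[
S_s:=\bigcup_{j=1}^k\big\{\theta(t\zeta_j(a)) : |a|\leq1,\ 0\leq t<1-s_j(1-|a|)\big\}.
\]
This is a Jordan domain in $D$ with $\partial S_s\cap\partial D=P$. The set $P$ cuts $\partial S_s$ into $k$ \emph{sides}.

\begin{lem}\label{star}
Let $h$ be a homeomorphism of $\C$. For some $s$, there is a homeomorphism $\Theta:\overline D\to\overline{S_s}$ fixing $P$ pointwise such that $h\circ\Theta$ is conformal on $D$.
\end{lem}

\begin{proof}
Let $\omega_j^*$ be the harmonic measure of $\alpha_j$ in $D$ at $\theta(0)$. Let $\omega_j(s)$ be the harmonic measure of the image of the $j$-th side in $h(S_s)$ at $h(\theta(0))$. It suffices to find $s$ with $\omega_j(s)=\omega_j^*$ for all $j$. Indeed, a conformal map $D\to h(S_s)$ that agrees with $h$ at $\theta(0)$ and at one point of $P$ then agrees with $h$ on all of $P$.

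The functions $\omega_j$ are continuous by Rad\'o's theorem \cite[Theorem~2.11]{Pom}. By the maximum principle, $\omega_j$ is non-increasing in $s_i$ for $i\neq j$. If some $s_i\to1$ while $s_j$ is fixed, then the boundary approaches the base point while the $j$-th side stays away from it, so $\omega_j\to0$ by Beurling's estimate.

Fix $s_1$ so close to $1$ that $\omega_j(s_1,\frac12,\ldots,\frac12)\leq\omega_j^*$ for $j\geq2$. Consider the non-empty set of all $(s_2,\ldots,s_k)$ for which $\omega_j(s)\leq\omega_j^*$ for $j\geq2$. On this set $\omega_1(s)\geq\omega_1^*$, so all coordinates stay away from $1$, and the set is compact. Take a point of it where $s_2+\cdots+s_k$ is largest. If $\omega_j(s)<\omega_j^*$ for some $j\geq2$, we could increase $s_j$ without leaving the set. So equality holds for $j\geq2$, and hence also for $j=1$.
\end{proof}

The third lemma stretches a cell without letting any ray move back and forth.

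\begin{lem}\label{coning}
Let $C$ be a bounded Jordan domain with $\partial C\subset K$. Let $T$ be a compact convex polygon, $c$ an interior point of $T$, and $\varepsilon>0$. Every homeomorphism $b:\partial C\to\partial T$ extends to a homeomorphism $B:\overline C\to T$ with the following property. For each ray $\gamma$ of each disc in $C$, there are $q\in\partial T$ and a continuous non-decreasing function $\sigma:[0,1]\to[0,1]$ such that
\[
\big|B(\gamma(t))-\big(c+\sigma(t)(q-c)\big)\big|<\varepsilon\quad\textrm{for } 0\leq t\leq1.
\]
\end{lem}

\begin{proof}
Identify $\overline C$ with $\overline\D$ by a homeomorphism. For every $\tau>0$ there is $r<1$ such that, once a ray of a disc in $C$ has reached $\{|z|\geq r\}$, the rest of that ray has diameter less than $\tau$. This is clear for discs of diameter less than $\tau$. For each of the finitely many other discs $D'$, choose $t_0<1$ such that its rays have diameter less than $\tau$ on $[t_0,1]$. The set $\theta_{D'}(\{|z|\leq t_0\})$ is compact in $\D$, and any $r$ close to $1$ will do.

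Given a large integer $m$, we can thus choose $0=r_0<r_1<\cdots<r_m=1$ successively so that, for every ray:
\begin{itemize}
\item after it reaches $\{|z|\geq r_1\}$, the function $b(z/|z|)$ oscillates by less than $1/m$ along it;
\item after it reaches $\{|z|\geq r_{j+1}\}$, where $1\leq j\leq m-2$, it stays in $\{|z|\geq r_j\}$.
\end{itemize}
Let $\psi$ be an increasing homeomorphism of $[0,1]$ with $\psi(r_j)=j/m$, and put
\[
B(r\xi):=c+\psi(r)(b(\xi)-c),\qquad 0\leq r\leq1,\ \xi\in\T.
\]
For a ray $\gamma$, let $\sigma(t):=\max_{t'\leq t}\psi(|\gamma(t')|)$. The second condition gives $0\leq\sigma(t)-\psi(|\gamma(t)|)\leq2/m$. Let $q$ be the value of $b(z/|z|)$ at the first point of $\gamma$ in $\{|z|\geq r_1\}$, or any point of $\partial T$ if there is no such point. Before that time $\sigma\leq1/m$, and afterwards the first condition applies. The error is therefore at most $(2\diam T+1)/m$.
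\end{proof}

\subsection{Proof of Proposition~\ref{halving}}

By compactness of $\T$, there is $\varepsilon>0$ such that every ray of $D$ can be cut into $n$ subarcs whose images under $h$ have diameter less than $\eta-4\varepsilon$. Apply Lemma~\ref{cells}, and write $C_j$ for the cell on the arc $\alpha_j$. We take $\delta$ so small that $\overline{C_j}\subset O$, that no $C_j$ contains a disc of $\cF$, and that
\begin{equation}\label{small}
\diam h(C_j)<\varepsilon,\qquad |h(\theta(t\zeta_j(a)))-h(\theta(t\zeta_j(0)))|<\varepsilon
\end{equation}
for all $j$, $a$ and $t$. Define $\Theta:\overline D\to\overline{S_s}$ by Lemma~\ref{star}. This gives (1).

Fix $j$. The closed region between $\alpha_j$ and the $j$-th side of the star is the image, under
\[
\kappa(a,t):=\theta(t\zeta_j(a)),
\]
of the triangle with vertices $(\pm1,1)$ and $(0,1-s_j)$. It meets $\overline{C_j}$ exactly in $\overline{\alpha_j}$, so their union is a closed Jordan domain $\overline{W_j}$. Let $T$ be the convex quadrilateral with vertices $(\pm1,1)$, $(0,1-s_j)$ and $(0,2)$. Extend $\kappa$ to a homeomorphism $T\to\overline{W_j}$ which takes the upper triangle onto $\overline{C_j}$. With $\beta(t):=h(\theta(t\zeta_j(0)))$, the inequalities \eqref{small} give
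\begin{equation}\label{one_dim}
|h(\kappa(a,t))-\beta(\min(t,1))|<\varepsilon\quad\textrm{for } (a,t)\in T.
\end{equation}

Let $0=t_0<\cdots<t_n=1$ cut $\beta$ into pieces of diameter less than $\eta-4\varepsilon$, and put $t_*:=t_{\lfloor n/2\rfloor}$. Each of the two paths $\beta|_{[0,t_*]}$ and $\beta|_{[t_*,1]}$ consists of at most $\lceil n/2\rceil$ pieces. Let $c:=(0,t_*)$ if $t_*>1-s_j$, and $c:=(0,1)$ otherwise. Then $c$ is interior to $T$, and every segment from $c$ to $\partial T$ lies in one of the half-planes $\{t\leq t_*\}$, $\{t\geq t_*\}$.

The map $\Theta$ on $\alpha_j$ and the identity on $\partial C_j\setminus\alpha_j$ together form a homeomorphism $\partial C_j\to\partial W_j$. Compose it with $\kappa^{-1}$, extend the result to $B:\overline{C_j}\to T$ by Lemma~\ref{coning}, and put $\Theta:=\kappa\circ B$ on $\overline{C_j}$. We take the error in that lemma so small that it is less than $\varepsilon$ after applying $h\circ\kappa$.

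The second coordinate is monotone along a segment. Hence, by \eqref{one_dim}, the image under $h\circ\Theta$ of any ray of a disc $D'\subset C_j$ is uniformly within $2\varepsilon$ of a path which moves monotonically along one of the two halves of $\beta$. It can therefore be cut into $\lceil n/2\rceil$ pieces of diameter less than $\eta$. Thus $N_\eta(h\circ\Theta,D')\leq\lceil n/2\rceil$.

Do this for every $j$. We obtain a homeomorphism of the open set $D\cup\bigcup_j(\alpha_j\cup C_j)$ onto itself which extends continuously by the identity to its boundary. Let $\Theta$ be the identity elsewhere. Since $\partial C_j\subset K$, a disc $D'\neq D$ either lies in some $C_j$ or is disjoint from this open set. This proves (2). \qed

\subsection{Proof of Theorem~\ref{thmA}}

\begin{lem}\label{stage}
Let $h$ be a homeomorphism of $\C$ which is conformal on the discs of a finite family $\cF\ni D_0$, and let $\varepsilon>0$. There are a finite family $\cF'\supset\cF$ and a homeomorphism $\Psi$ of $\C$, equal to the identity on the discs of $\cF$, such that:
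\begin{enumerate}
\item $h\circ\Psi$ is conformal on the discs of $\cF'$;
\item each disc outside $\cF'$, and its image under $h\circ\Psi$, has diameter less than $\varepsilon$;
\item if $\Psi(z)\neq z$, then $z$ and $\Psi(z)$ lie in the $\varepsilon$-neighborhood of one and the same disc outside $\cF$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\eta=\varepsilon/3$. We correct discs one after another, each time leaving fixed the discs of $\cF$ and those already corrected. First correct the finitely many discs outside $\cF$ of diameter at least $\varepsilon$. Then let $n$ be the largest value of $N_\eta$, for the current homeomorphism, among the remaining discs. If $n\geq2$, finitely many discs attain it, and we correct one of them. Since $\lceil n/2\rceil<n$, this does not raise the maximum, and it lowers the number of remaining discs with $N_\eta=n$. After finitely many corrections, $N_\eta=1$ for every remaining disc. The image of such a disc has diameter at most $2\eta$. So (1) and (2) hold for the composition $\Psi=\Theta_1\circ\cdots\circ\Theta_m$ of the corrections.

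To obtain (3), we choose the neighborhoods $O$ suitably. Put $\Psi_i:=\Theta_1\circ\cdots\circ\Theta_i$. We maintain the following property for every set $Y$ which is a point or the closure of a remaining disc: either $\Psi_i$ is the identity on $Y$, or $Y\cup\Psi_i(Y)$ lies in the open $\varepsilon$-neighborhood of a disc outside $\cF$.

Let $D$ be the next disc to be corrected. In both cases $\overline D\cup\Psi_i(\overline D)$ lies in such a neighborhood $U$. Choose $O\supset\overline D$ with $O\cup\Psi_i(O)\subset U$. If $\Theta_{i+1}$ is the identity on $Y$, nothing changes for $Y$. Otherwise $Y\subset O$, and since $\Theta_{i+1}(O)=O$, we get $Y\cup\Psi_{i+1}(Y)\subset U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Start from the identity and correct one bounded disc $D_1$, leaving $D_0$ fixed. This gives a homeomorphism $h_0$ which is the identity on $D_0$ and maps $D_1$ conformally onto a proper subdomain of itself. Put $\cF_0=\{D_0,D_1\}$.

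By Lemma~\ref{stage}, we obtain inductively finite families $\cF_k$ and homeomorphisms $h_{k}=h_{k-1}\circ\Psi^{(k)}$, conformal on the discs of $\cF_k$, such that the discs outside $\cF_k$ and their images under $h_k$ have diameter less than $2^{-k}$. In passing from $k\geq1$ to $k+1$, take $\varepsilon<2^{-k-1}$ so small that the $\varepsilon$-neighborhoods of the discs outside $\cF_k$, and their images under $h_k$, have diameter less than $2^{1-k}$. Property (3) then gives
\[
\sup|h_{k+1}-h_k|\leq2^{1-k},\qquad \sup|h_{k+1}^{-1}-h_k^{-1}|\leq2^{1-k}.
\]
So the maps $h_k$ converge uniformly to a homeomorphism $h_\infty$. It agrees with $h_k$ on the discs of $\cF_k$, and every disc belongs to some $\cF_k$. Hence $h_\infty$ is conformal off $K$. It is the identity on $D_0$ but not on $D_1$, so it is not a M\"obius map.
\end{proof}

\section{Gaskets from Unlinked Groups}\label{unlinked_sec}

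In this section and the next, $\Gamma$ is as in Theorem~\ref{thmB}. We assume that it is non-elementary, since otherwise all four statements of that theorem hold trivially.

\begin{thm}\label{unlinked}
If $\Gamma$ is not linked, then $\Lambda(\Gamma)$ contains a gasket.
\end{thm}

Let $\mathbb A$ be the set of classes of a sparse partition with more than one class. The group $\Gamma$ acts on $\mathbb A$, and a non-elementary subgroup fixes at most one point of $\mathbb A$.

Let $L\leq\Gamma$ be finitely generated, torsion-free and orientation-preserving. A \emph{colouring} for $L$ is a locally constant $L$-equivariant map $\phi:\Omega(L)\to\mathbb A$. By Selberg's lemma, some such $L$ has finite index in $\Gamma$, and the partition gives it a non-constant colouring. A group with a non-constant colouring has disconnected $\Omega(L)$, so it is non-elementary and $\chi(L)\leq0$. We may therefore fix $L$ and a non-constant colouring $\phi$ with $\chi(L)$ \emph{as large as possible}. Write $M=M_L$ and $\widetilde M=\mathbb H^3\cup\Omega(L)$.

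\begin{lem}\label{cutting}
Let $S\subset M$ be a finite disjoint union of compact, properly embedded discs or incompressible annuli. Suppose that $\phi$ is constant on the boundary of each component of the preimage of $S$ in $\widetilde M$. Then $\widetilde M$, cut along this preimage, has a piece $\widetilde N$ such that $\phi$ is non-constant on $\widetilde N\cap\Omega(L)$. The stabilizer $L'$ of any such piece has a non-constant colouring.
\end{lem}

\begin{proof}
Call the components of the preimage of $S$ \emph{walls}. Two pieces adjacent along a wall share points of $\Omega(L)$, and any two pieces are joined by a finite chain of adjacent ones. Hence $\phi$ cannot be constant on every piece.

The quotient $N=\widetilde N/L'$ is a component of $M$ cut along $S$, and $L'=\pi_1(N)$ is finitely generated. The manifold $N$ is the union of a compact set and finitely many cusp neighborhoods of $M$, and these are also cusp neighborhoods of $M_{L'}$. So $N$ embeds in $M_{L'}$ as a closed subset. It follows that $\widetilde N$ is closed in $\mathbb H^3\cup\Omega(L')$, and that its frontier there is the locally finite union of its walls.

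As $\mathbb H^3\cup\Omega(L')$ is simply connected, each component of the complement of $\widetilde N$ is adjacent to exactly one wall. Give the points of $\Omega(L')$ in this component the colour of the boundary of that wall, and keep $\phi$ on $\widetilde N\cap\Omega(L)$. The resulting map on $\Omega(L')$ is locally constant, $L'$-equivariant and non-constant.
\end{proof}

The manifold $N$ in this proof is aspherical, so $\chi(L')=\chi(N)$.

\begin{lem}\label{simply}
Every component of $\Omega(L)$ is simply connected.
\end{lem}

\begin{proof}
Otherwise the loop theorem gives a properly embedded disc $S\subset M$ whose boundary is essential in $\partial M$. Its lifts have connected boundary, so Lemma~\ref{cutting} applies. Cutting along $S$ gives one or two manifolds whose Euler characteristics add up to $\chi(L)+1$. If there are two, neither is a ball, so both have non-positive Euler characteristic. In either case $\chi(L')\geq\chi(L)+1$, contrary to the choice of $L$.
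\end{proof}

\begin{lem}\label{elementary}
The common stabilizer in $L$ of two distinct components of $\Omega(L)$ is elementary.
\end{lem}

\begin{proof}
Suppose that a non-elementary subgroup $H\leq L$ preserves components $U\neq V$. Each loxodromic element of $H$ preserves a curve in $U$ and a curve in $V$. An equivariant homotopy between these curves projects to a singular annulus in $M$, which is essential since $U\neq V$. By Lemma~\ref{simply} and (K3), the element is conjugate into the fundamental group of a component of the characteristic submanifold.

These finitely many groups cannot all be abelian. For then the axes of $H$ would cover finitely many closed geodesics, and would form a locally finite family in $\mathbb H^3$; but infinitely many axes of a Schottky subgroup of $H$ meet a fixed ball. So there is a component $W$ which is an interval bundle with $\chi(W)<0$. Its frontier $S$ is a union, possibly empty, of incompressible annuli.

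A component $\widetilde W$ of the preimage of $W$ meets $\Omega(L)$ in two connected sets. Both are preserved by a subgroup of index at most two in the stabilizer of $\widetilde W$. This subgroup is non-elementary, so the two sets have the same colour. Thus $\phi$ is constant on $\widetilde W\cap\Omega(L)$, and Lemma~\ref{cutting} applies to $S$. The piece it provides covers a component $N$ of $\overline{M\setminus W}$. Every such component contains an incompressible annulus, and so has non-positive Euler characteristic. Therefore
\[
\chi(L')=\chi(N)\geq\chi(M)-\chi(W)>\chi(L),
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unlinked}]
The set $\Omega(L)$ has at least two components. Their closures are locally connected by Lemma~\ref{simply} and (K2). Their boundaries meet pairwise in at most two points by Lemma~\ref{elementary} and (K1).

Normalize so that a component $U_0$ contains $\infty$, and let $G$ be a component of $\hC\setminus\overline{U_0}$ which contains another component of $\Omega(L)$. Then $G$ is a bounded Jordan domain with $\partial G\subset\partial U_0$. The hulls of the components of $\Omega(L)$ in $G$ lie in $G$, and any two are nested or disjoint. Their diameters tend to zero by (K1), so each lies in a maximal one.

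The maximal hulls and $\hC\setminus\overline G$ are disjoint Jordan domains whose boundaries lie in the boundaries of distinct components of $\Omega(L)$. They form a packing which covers $\Omega(L)$. Its gasket is contained in $\Lambda(L)\subset\Lambda(\Gamma)$.
\end{proof}

\section{Linked Groups Have Removable Limit Sets}\label{linked_sec}

\begin{thm}\label{linked}
If $\Gamma$ is linked, then $\Lambda(\Gamma)$ is Sobolev removable.
\end{thm}

Write $\Lambda=\Lambda(\Gamma)$ and $\Omega=\Omega(\Gamma)$, and normalize so that $\infty\in\Omega$. Fix a continuous $u:\hC\to\R$ in $W^{1,2}(\Omega)$.

\subsection{Energy on the Cayley Graph}

A \emph{test measure} on a domain $U$ is a probability measure with bounded spherical density and compact support in $U$. If $\mu,\nu$ are test measures on $U$, choose a smooth domain $Q$ which contains their supports and has compact closure in $U$. By the Poincar\'e inequality and the conformal invariance of energy,
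\begin{equation}\label{poincare}
\Big|\int u\circ g\,d\mu-\int u\circ g\,d\nu\Big|^2\leq C\int_{g(Q)}|\nabla u|^2
\end{equation}
for every injective conformal or anti-conformal map $g$ of $U$ into the open set on which $u$ is Sobolev. The constant $C$ does not depend on $g$.

For a test measure $\mu$ on a component of $\Omega$, define $f_\mu:\Gamma\to\R$ by
\[
f_\mu(g):=\int u\circ g\,d\mu.
\]
Note that $f_{h_*\mu}=f_\mu^h$ for $h\in\Gamma$.

\begin{prop}\label{energy}
If $\Gamma$ is linked, then $f_\mu^h-f_\mu\in\ell^2(\Gamma)$ for every $h\in\Gamma$.
\end{prop}

\begin{proof}
The translates of a compact subset of $\Omega$ have bounded overlap. So \eqref{poincare} shows that $f_\mu-f_\nu\in\ell^2(\Gamma)$ when $\mu$ and $\nu$ are test measures on the same component. Call two components $U,V$ equivalent if this holds for test measures $\mu$ on $U$ and $\nu$ on $V$. This defines a $\Gamma$-invariant partition of the components.

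Suppose that a non-elementary subgroup $H$ preserves the class of $U$ and the class of $V$. Then $f_\mu^h-f_\mu$ and $f_\nu^h-f_\nu$ are in $\ell^2(\Gamma)$ for all $h\in H$. The function $f_\mu-f_\nu$ tends to zero at infinity, because $u$ is uniformly continuous and the spherical diameters of the translates of a compact subset of $\Omega$ tend to zero. Since $H$ contains a non-abelian free group, Lemma~\ref{free} gives $f_\mu-f_\nu\in\ell^2(\Gamma)$. So the two classes coincide.

The partition is therefore sparse, and has only one class. In particular $h(U)$ is equivalent to $U$ for every $h\in\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{linked}}

We verify the hypothesis of Lemma~\ref{lines}. Fix a test measure $\mu$ and put $f=f_\mu$. Constants $C$ below depend only on $\Gamma$ and on the choices made in the next two paragraphs.

Use the upper half-space model, fix $o\in\mathbb H^3$, and let $r_g$ be the Euclidean height of $g(o)$. For a small disc $Q$ with closure in $\Omega$, the spherical area of $g(Q)$ is comparable to $r_g^2$. Hence $\sum_g r_g^2<\infty$. The vertical rays $\{(x,t):0<t\leq1\}$, $x\in\Lambda$, lie in a closed neighborhood $\mathcal N$, of fixed hyperbolic radius, of the convex hull of $\Lambda$.

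By geometric finiteness \cite{Bow}, there is an invariant family of open horoballs $B$ with disjoint closures, one at each parabolic fixed point, such that $\Gamma$ acts cocompactly on $\mathcal N\setminus\bigcup B$ and the stabilizer of $B$ acts cocompactly on $\mathcal N\cap\partial B$. Let $B_1,\ldots,B_k$ represent the orbits of horoballs, with stabilizers $P_1,\ldots,P_k$. To $B=g(B_j)$ we associate the coset $gP_j$. Each $P_j$ acts on the Euclidean plane $\partial B_j$ as a discrete group of isometries, so word distance in $P_j$ is comparable, up to an additive constant, to horospherical distance in an orbit. Choose a finite symmetric generating set $\Sigma$ of $\Gamma$ which contains generators of every $P_j$ and all elements that move $o$ by at most a sufficiently large constant.

Put
\[
e_g:=\max_{h\in\Sigma}|f(gh)-f(g)|,
\]
and let $E_B$ be the sum of $e_g^2$ over the coset of $B$. By Proposition~\ref{energy}, both $\sum_ge_g^2$ and $\sum_BE_B$ are finite. To a horizontal or vertical line $\ell\subset\C$ containing no parabolic fixed point, we attach two kinds of intervals.

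\emph{Intervals for group elements.} If $g(o)$ is within a sufficiently large fixed distance of the vertical half-plane over $\ell$, put $I_g:=[f(g)-e_g,f(g)+e_g]$. Among the lines in a given direction, those for which this happens have measure at most $Cr_g$.

\emph{Intervals for horoballs.} Let $B$ have Euclidean diameter $R_B<1$ and base point $p$, and suppose that $s:=\operatorname{dist}(p,\ell)\leq R_B/2$. The top of $B$ lies in $\mathcal N\cap\partial B$. It is therefore within bounded distance of $g_B(o)$ for some $g_B$ in the coset of $B$, and $R_B\leq Cr_{g_B}$. Each element is $g_B$ for at most $k$ horoballs, so $\sum R_B^2<\infty$.

A point of $\partial B$ above $\ell$ is at Euclidean distance at least $s$ from $p$. Inverting at $p$, we see that its horospherical distance from the top of $B$ is at most $R_B/s$. If this point is also in $\mathcal N$, then it is within bounded distance of $g(o)$ for an element $g$ joined to $g_B$ by at most $CR_B/s$ steps inside the coset. By the Cauchy--Schwarz inequality,
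\[
|f(g)-f(g_B)|\leq C(E_BR_B/s)^{1/2}.
\]
Let $I_B$ be the closed interval with center $f(g_B)$ and this radius.

The integral, over all lines in a given direction, of the total length of the intervals is at most
\[
C\sum_gr_ge_g+C\sum_BR_BE_B^{1/2}<\infty.
\]
So the total length is finite for almost every $\ell$.

Let $x\in\ell\cap\Lambda$, and descend the vertical ray to $x$. Since $x$ is not parabolic, the ray leaves every horoball it enters, and it enters each at most once. We start low enough that it meets no horoball of diameter at least $1$. Mark successive points on the ray, outside the open horoballs and tending to $x$, so that two consecutive points either are within hyperbolic distance $1$ or are the entry and exit points of a horoball. The $n$-th point is within bounded distance of an orbit point $g_n(o)$, and at entry and exit points we choose $g_n$ in the coset as above.

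Then $f(g_n)$ and $f(g_{n+1})$ lie in $I_{g_n}$ in the first case, and in $I_B$ in the second. Each interval is used finitely many times. Finally, $g_n(o)\to x$, so $g_n\to x$ uniformly on the support of $\mu$, and $f(g_n)\to u(x)$. By Lemma~\ref{lines}, $u\in W^{1,2}(\hC)$. \qed

\begin{proof}[Proof of Theorem~\ref{thmB}]
Theorem~\ref{thmA} gives (1)$\Rightarrow$(2), since a compact subset of a removable set is removable. Theorem~\ref{unlinked} gives (2)$\Rightarrow$(3), and Theorem~\ref{linked} gives (3)$\Rightarrow$(4). The implication (4)$\Rightarrow$(1) was noted in Subsection~\ref{sobolev_subsec}.
\end{proof}

\section{Reflection Groups and Critically Fixed Maps}\label{graph_sec}

We now prove Theorem~\ref{thmC}. Let $\cG$ be a simple $2$-connected plane graph with at least three vertices.

\subsection{Kissing Reflection Groups}

We recall the following from \cite{LLM22}. The group $\Gamma=\Gamma_\cG$ is geometrically finite. It is the free product of groups of order two, one for each vertex $v$ of $\cG$, and we denote the corresponding generator by $v$ as well. For a set $V$ of vertices, let $\Gamma_V$ be the subgroup they generate. For a face $F$, we write $v\in F$ if $v$ is a vertex of $F$, and $\Gamma_F$ for the subgroup generated by these vertices. The interstice of the circle packing corresponding to $F$ lies in a component $\Omega_F$ of $\Omega(\Gamma)$ with stabilizer $\Gamma_F$. Each orbit of components contains exactly one $\Omega_F$.

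The group $\Gamma_V$ is virtually cyclic if $|V|\leq2$, and contains a non-abelian free group if $|V|\geq3$.

\begin{prop}\label{graph_group}
The group $\Gamma_\cG$ is linked if and only if the graph $\cG$ is linked.
\end{prop}

\begin{proof}
Let $\cG$ be linked. A sparse partition of the components induces, through $F\mapsto\Omega_F$, a partition of the faces. Each vertex of a class of faces preserves the corresponding class of components. So two distinct classes of faces have at most two vertices in common, and there is only one class of faces. The corresponding class of components contains every $\Omega_F$ and is preserved by every generator. Hence it contains all components.

Conversely, let the faces be divided into $m\geq2$ classes whose vertex sets $V_1,\ldots,V_m$ pairwise have at most two elements in common. For $F$ in the $i$-th class, label the component $g(\Omega_F)$ by the pair $(i,g\Gamma_{V_i})$. The labels define an invariant partition with more than one class.

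The cosets $g\Gamma_{V_i}$ span subtrees of the Cayley tree of $\Gamma$. If two such subtrees are disjoint, their common stabilizer fixes the segment joining them and is trivial. If the subtrees of two distinct labels meet, then their indices $i,j$ differ, and the common stabilizer is conjugate to $\Gamma_{V_i}\cap\Gamma_{V_j}=\Gamma_{V_i\cap V_j}$, which is elementary. So the partition is sparse.
\end{proof}

\subsection{Critically Fixed Anti-rational Maps}

Let $R=R_\cG$, with Julia set $J$. Since $R$ is hyperbolic, $J$ has zero area. We use the following description \cite{Gey,LLM22}. The closures of the fixed internal rays of $R$ form its \emph{Tischler graph}, which is dual to $\cG$. Thus the faces $F$ of $\cG$ correspond to the critical points of $R$, with immediate basins $U_F$. The vertices $v$ of $\cG$ correspond to the faces $\Delta_v$ of the Tischler graph. Each $\Delta_v$ is a Jordan domain, and $R:\overline{\Delta_v}\to\hC\setminus\Delta_v$ is a homeomorphism. We denote its inverse by $\rho_v$.

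\begin{prop}\label{julia}
If $\cG$ is linked, then $J$ is Sobolev removable.
\end{prop}

\begin{proof}
Normalize so that $\infty$ is a critical point, and let $u\in W^{1,2}(\hC\setminus J)$ be continuous on $\hC$. For a face $F$ and a vertex $v$, put
\[
U_{F,v}:=\rho_v(U_F\setminus\overline{\Delta_v}).
\]
If $v\in F$, this is the sector $U_F\cap\Delta_v$ between two consecutive fixed rays. If $v\notin F$, it is a Fatou component. In both cases it is a domain in $\Delta_v\setminus J$. Choose a test measure $\mu_{F,v}$ on it.

For a reduced word $g=v_1\cdots v_n\in\Gamma$ with $n\geq1$, let $\tau_g:=\rho_{v_1}\circ\cdots\circ\rho_{v_{n-1}}$, regarded as a map on $\overline{\Delta_{v_n}}$. Define $f_F:\Gamma\to\R$ by $f_F(1):=0$ and
\[
f_F(g):=\int u\circ\tau_g\,d\mu_{F,v_n}.
\]

We first make two observations about the maps $\tau_g$. Let $Q\subset\Delta_v\setminus J$ be compact. The iterates of $R$ converge uniformly on $Q$ to the set of critical points, which misses $Q$. So an orbit visits $Q$ a bounded number of times. The sets $\tau_g(Q)$, for words $g$ of a given length ending in $v$, are disjoint. Hence the sets $\tau_g(Q)$, for all $g$ ending in $v$, have bounded overlap. They also avoid a neighborhood of $\infty$.

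Next, remove from $\overline{\Delta_v}$ small open B\"ottcher discs about the critical points, to get a closed Jordan domain $Z_v$ containing $J\cap\overline{\Delta_v}$ and the supports of all the measures $\mu_{F,v}$. Put $Z_g:=\tau_g(Z_{v_n})$. The postcritical set of $R$ misses a simply connected neighborhood of $Z_v$, and $\tau_g$ extends injectively to it for all $g$ ending in $v$. By the Koebe distortion theorem, $(\diam Z_g)^2\leq C\area\tau_g(Q)$ for a fixed closed disc $Q$ in the interior of $Z_v\setminus J$. Therefore
\begin{equation}\label{shadows}
\sum_g(\diam Z_g)^2<\infty.
\end{equation}
In particular, $f_F-f_{F'}$ tends to zero at infinity for any two faces $F,F'$.

Now let $w\in F$, and let $g$ end in $v\neq w$. The measure $\mu_{F,w}$ is supported in $U_F\cap\Delta_w\subset U_F\setminus\overline{\Delta_v}$. So $\nu:=(\rho_v)_*\mu_{F,w}$ is a test measure on $U_{F,v}$, and $f_F(gw)=\int u\circ\tau_g\,d\nu$. Apply \eqref{poincare} to $\mu_{F,v}$, $\nu$ and $\tau_g$, and sum over $g$ using bounded overlap. Every pair $\{g,gw\}$ other than $\{1,w\}$ occurs in this way, so
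\[
f_F^w-f_F\in\ell^2(\Gamma)\quad\textrm{whenever } w\in F.
\]
Call $F$ and $F'$ equivalent if $f_F-f_{F'}\in\ell^2(\Gamma)$. Then $f_F^w-f_F\in\ell^2(\Gamma)$ for every vertex $w$ of the class of $F$. By Lemma~\ref{free}, two classes with three common vertices coincide. As $\cG$ is linked, there is only one class. Fix a face $F$, put $f=f_F$, and let $g^-$ denote the word $g$ with its last letter removed. We have shown that
\begin{equation}\label{tree_energy}
\sum_{g\neq1}|f(g)-f(g^-)|^2<\infty.
\end{equation}

To a line $\ell$, attach the intervals $I_g$ with endpoints $f(g^-)$ and $f(g)$, for those $g$ with $Z_g\cap\ell\neq\emptyset$. The integral of their total length over the lines in a given direction is at most $\sum_g|f(g)-f(g^-)|\diam Z_g$. This is finite by \eqref{shadows} and \eqref{tree_energy}.

Let $x\in\ell\cap J$. Since $R(\overline{\Delta_v})=\bigcup_{w\neq v}\overline{\Delta_w}$, we can choose vertices $v_1,v_2,\ldots$ with $v_{n+1}\neq v_n$ and $R^{\circ(n-1)}(x)\in\overline{\Delta_{v_n}}$. For $g_n=v_1\cdots v_n$ we have $x\in Z_{g_n}$, and $f(g_n)$ is an average of $u$ over $Z_{g_n}$. Hence $f(g_n)\to u(x)$, while $f(g_n),f(g_{n+1})\in I_{g_{n+1}}$. Lemma~\ref{lines} gives $u\in W^{1,2}(\hC)$.
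\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Statements (1) and (2) are equivalent by Theorem~\ref{thmB} and Proposition~\ref{graph_group}, and (1) implies (3) by Proposition~\ref{julia}. If $\cG$ is not linked, then $\Lambda(\Gamma_\cG)$ contains a gasket. A homeomorphism of the sphere carries $\Lambda(\Gamma_\cG)$ onto $J$ \cite[Theorem~B]{LMMN}. So $J$ also contains a gasket, and it is not removable by Theorem~\ref{thmA}.
\end{proof}

\end{document}
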